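# On the Reachability Problem for Vector Addition Systems Controlled by Tree-Adjoining Grammars

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a language-controlled vector addition system, the sequence of counter updates must belong to a given language. Context-free control gives pushdown VASS, whose reachability problem was recently proved decidable. We determine how far decidability extends to mildly context-sensitive control. Reachability is decidable, in every dimension, for tree-adjoining grammars, for every level of Weir's control hierarchy, and for ordered multi-stack automata. It is undecidable, already with one counter, for multiple context-free grammars of fan-out two and for well-nested ones of fan-out three. Tree-adjoining grammars are therefore the largest decidable class in these two hierarchies. The decision procedure carries the KLM decomposition of derivation trees over to grammars with infinitely many rules.

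## 1 Introduction

Vector addition systems with states (VASS) model concurrent programs by a finite control and counters that must stay nonnegative. Their reachability problem was proved decidable by the KLM decomposition [14, 17, 21], and it is Ackermann-complete [7, 19, 20].

A finite control accepts a regular language of counter updates, and it is natural to allow richer languages. Context-free control gives grammar vector addition systems (GVAS), or pushdown VASS. Their reachability problem was decided for finite index by Atig and Ganty [3], in dimension one by Bizière and Czerwiński [4], and in general by Guttenberg, Keskin and Meyer [12]. Bizière, Leroux and Sutre settled the related problem for branching systems [5]. With a stack of order two, one counter already makes coverability undecidable [23].

Between the context-free languages and those of order two lie the tree-adjoining languages [26]. They form the second level of Weir's hierarchy [27] and of the hierarchy of well-nested multiple context-free grammars (MCFG) [13, 24]. Such classes also arise from concurrent recursive programs. The usual decidable restrictions of multi-stack automata [6, 15, 16] have bounded treewidth, and Aiswarya et al. show that the systems of bounded special treewidth have exactly the multiple context-free languages [1]. It is thus natural to ask which of these classes can be combined with counters. To our knowledge, this was unanswered even for tree-adjoining grammars.

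There are two obstacles. First, a spine of a tree-adjoining derivation contributes to two distant parts of the run, and a stack synchronizes them. Running the two parts in parallel takes a fresh copy of the counters, while spines nest to unbounded depth. Second, a spine seen from outside is one rule drawn from an infinite set. Neither the number of rules nor the index can then drive an induction.

*Our contribution.* We prove the following two theorems.

**Theorem 1.1.** *Reachability is decidable for vector addition systems controlled by tree-adjoining grammars, by any level of Weir's hierarchy, or by ordered multi-stack automata.*

**Theorem 1.2.** *Reachability and coverability are undecidable with one counter under MCFG of fan-out 2, and under non-branching MCFG of fan-out 3. They are undecidable with three counters under scope-bounded two-stack automata.*

Hence, among MCFG and well-nested MCFG of fan-out $k$, reachability is decidable exactly when $k=1$, or when $k=2$ and the grammar is well-nested. The first level of Theorem 1.1 is the decidability result of [12]. Our proof does not rely on that result. Unlike [12], it gives no complexity bound.

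We follow the strategy that Xue and Fu [28] use for thin one-dimensional GVAS. A derivation tree is divided into strongly connected components. An *algebraic* decomposition isolates the rules used boundedly often, and a *combinatorial* decomposition writes bounded counters into the nonterminals. A rank built on the geometric dimension decreases until the components are perfect.

Several other ideas are borrowed. Our tame sets are a weaker form of the asymptotic overapproximations of Guttenberg, Czerwiński and Lasota [11], which go back to Leroux's linearizations [18]. Proposition 4.8 is a variant of their theorem on monotone extended VASS, which we reprove under our weaker hypothesis. Two-sided pumping in branching components, and decomposition when it fails, come from [12]. Grammars with a language of rules are classical [25]. The new ingredients are a decomposition that works for infinite rule sets, and a self-checking treatment of components that cannot be pumped (Section 5.3 and Algorithm 1).

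*Outline.* Section 2 fixes notation. Section 3 presents the control languages and the undecidable cases. Section 4 introduces KLM components, and Section 5 decomposes them. Section 6 treats perfect components and proves Theorem 1.1. The appendices contain the deferred proofs.

## 2 Preliminaries

Vectors are compared componentwise. We write $\mathbf 1$ for the all-ones vector and $e_i$ for a unit vector. For a set $A$ of coordinates, $\mathbb N^A$ is the set of natural vectors that vanish outside $A$.

A *step* of dimension $d$ is a pair $(u,v)\in\mathbb N^d\times\mathbb N^d$. It takes any $c\ge u$ to $c-u+v$, and its *displacement* is $v-u$. An integer vector is read as the step formed by its negative and positive parts. For a word $w$ of steps, $l\xrightarrow{w}r$ means that $w$ takes $l$ to $r$. Its total displacement is $\Delta(w)$, and $\|w\|$ is the sum of all entries of its steps. Runs can be translated by natural vectors. Executability is checked on each counter separately, and $w$ is executable from every vector above $\|w\|\mathbf 1$.

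A *linear set* is $L=b+\mathbb N(P)$ with $P\subseteq\mathbb Z^n$ finite. Its *dimension* is that of the span of $P$. A *direction* of $L$ is an integer vector $\sum_{p\in P}\lambda_pp$ with all $\lambda_p>0$ rational, that is, an integer point in the relative interior of the cone of $P$. Semilinear sets are finite unions of linear sets. They are effectively the Presburger-definable sets [10], and each is a finite union of linear sets with linearly independent periods [8]. By Dickson's lemma, a downward-closed subset of $\mathbb N^n$ is described by the finitely many minimal vectors outside it.

**Lemma 2.1 (Euler condition [9]).** *Let $\Theta$ be a finite multiset of context-free rules and $H$ a nonempty finite multiset of nonterminals. Suppose that each nonterminal occurs as often among the left sides of $\Theta$ as in $H$ and the right sides together. Suppose also that every left side is reachable from $H$ through rules of $\Theta$. Then some forest of complete derivation trees with roots $H$ uses exactly the rules $\Theta$.*

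## 3 Language-Controlled Vector Addition Systems

### 3.1 Control Languages

*Weir's hierarchy.* Let $\mathcal W_1$ be the class of context-free languages. Take a context-free grammar in which each right side has one distinguished symbol, which is a nonterminal, a terminal or $\varepsilon$. Following distinguished children partitions the inner nodes of a derivation tree into paths, called *spines*. Given a language $C$ over the set of rules, keep the trees in which every spine, read downwards, spells a word of $C$. The languages so obtained with $C\in\mathcal W_k$ form $\mathcal W_{k+1}$. The class $\mathcal W_2$ is effectively the class of tree-adjoining languages [27], and hence of linear indexed and head languages [26].

*Multiple context-free grammars.* A nonterminal of an MCFG [24] derives tuples of words. A rule $A(s_1,\dots,s_j)\leftarrow B_1(\bar x_1),\dots,B_n(\bar x_n)$ builds the $s_i$ from terminals and the body variables, each variable used once. The *fan-out* is the largest length of a tuple. A rule is *non-branching* if $n\le1$. It is *well-nested* if it keeps the variables of each body atom in order and does not interleave two atoms as $x\,y\,x'\,y'$. Well-nested MCFG of fan-out 2 generate exactly the tree-adjoining languages [13].

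*Multi-stack automata.* A transition reads a letter, pushes a symbol, or pops a symbol. Acceptance requires a final state and empty stacks. The automaton is *ordered* [6] if it may pop stack $i$ only when stacks $1,\dots,i-1$ are empty. Ordered automata simulate bounded-phase ones [2, 15], so Theorem 1.1 covers those too. An automaton is *scope-bounded* [16] if boundedly many changes of the active stack separate each push from its pop.

### 3.2 Related Problems

Let $L$ be a language over a finite subset of $\mathbb Z^d$, and let $s,t\in\mathbb N^d$. *Reachability* asks whether $s\xrightarrow{w}t$ for some $w\in L$. *Coverability* asks the same with $t$ replaced by some $t'\ge t$.

**Table 1. Reachability under different control languages.**

| Control | Counters | Status |
|---|---|---|
| Regular | any | Ackermann-complete [7, 19, 20] |
| Context-free | any | Decidable [12] |
| Tree-adjoining, and every $\mathcal W_k$ | any | Decidable (Theorem 1.1) |
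| Ordered multi-stack | any | Decidable (Theorem 1.1) |
| MCFG, fan-out 2 | 1 | Undecidable (Theorem 1.2) |
| Well-nested MCFG, fan-out 3 | 1 | Undecidable (Theorem 1.2) |
| Scope-bounded, two stacks | 3 | Undecidable (Theorem 1.2) |

The undecidable cases rest on one pattern: each step of a simulated machine leaves a debt that is paid only after the next step has begun. Theorem 1.2 is proved in Appendix A.

## 4 KLM Components

### 4.1 Tame Sets

The relations we meet are not semilinear, but they are close to semilinear in the following sense.

**Definition 4.1.** A linear set $L$ is *asymptotic to* $X\subseteq\mathbb Z^n$ if, for every $x\in L$ and every direction $w$ of $L$, there is $m\ge1$ such that $x+jmw\in X$ for all $j\ge1$. The set $X$ is *tame* if:

- **(T1)** for every semilinear $S$, the set $X\cap S$ is covered by finitely many linear subsets of $S$ that are asymptotic to $X$;
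- **(T2)** $X$ comes with an algorithm that decides, given a semilinear $S$, whether $X\cap S$ is empty.

Replacing $m$ by a multiple keeps the ray inside $L$, so an asymptotic set meets $X$. A linear subset of $L$ of the same dimension is again asymptotic, because its directions are directions of $L$.

Whenever we say that a set is tame, we include that its algorithm is computed from those of the data. The cover in (T1) is never computed.

A *certificate* for $X$ is a pair $(S',Y)$ with $S'$ semilinear, $Y$ tame and $X\cap S'=Y\cap S'$. We say that it *certifies* the semilinear subsets of $S'$. The next three lemmas are proved in Appendix B.

**Lemma 4.2 (Criterion).** *Let $X$ be recursively enumerable, and fix a recursively enumerable family of certificates for $X$. Suppose that every linear set $S$ is a finite union of sets, each of which is certified, or linear and asymptotic to $X$, or linear and of smaller dimension than $S$. Then $X$ is tame.*

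**Lemma 4.3 (Closure).** *Semilinear sets are tame. Tame sets are closed under finite unions, intersections, products and integer affine images. In particular, tame relations are closed under composition.*

For a tame set $\Pi\subseteq\mathbb Z^n$, let $M$, $G$ and $K$ be the monoid, the group and the closed convex cone that it generates. Put $Z=G\cap K$. An *envelope* of $\Pi$ is a semilinear monoid that contains $\Pi$. Being an envelope is decidable by (T2).

**Lemma 4.4 (Characteristic monoid).**

1. *$K$ is rational polyhedral, so $Z$ is an envelope.*
2. *For $z\in G$ and an integer point $w$ in the relative interior of $K$, there is $m\ge1$ with $z+jmw\in M$ for all $j\ge1$.*
3. *Let $f$ be an integer affine map and $S$ a semilinear set. Then $S\cap f^{-1}(Z)$ is a finite union of linear sets $S'$, each of one of two kinds.*
   - **Bounded:** *some integer linear form $\varphi$ is nonnegative and not identically zero on $\Pi$, and $\varphi\circ f$ is constant on $S'$.*
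   - **Generic:** *the linear part of $f$ sends every direction of $S'$ into the relative interior of $K$.*

### 4.2 Admissible Languages

From now on, letters are vectors in some $\mathbb N^k$. This covers finite alphabets, steps, and disjoint unions of both. An *interpretation* of dimension $e$ is a set $\tau\subseteq\mathbb N^k\times(\mathbb N^e\times\mathbb N^e)$ that assigns steps to letters. Let $[L]_\tau$ be the set of pairs $(c,c')$ such that some word of $L$ takes $c$ to $c'$ after each letter is replaced by one of its steps.

**Definition 4.5.** A language $L$ is *admissible* if $[L]_\tau$ is tame for every tame interpretation $\tau$ of any dimension.

Theorem 1.1 will follow once its languages are shown to be admissible.

A *transducer* consists of a tame set $\eta$ of triples $(a,b,s)$, where $a,b$ are letters and $s$ is a step on $h$ *private* counters, and a semilinear set $C\subseteq\mathbb N^h\times\mathbb N^h$. It maps $a_1\cdots a_n$ to $b_1\cdots b_n$ if there are $(a_i,b_i,s_i)\in\eta$ and $(c,c')\in C$ with $c\xrightarrow{s_1\cdots s_n}c'$. Private counters can hold a finite control, with one counter per state. They can also accumulate sums, which $C$ tests at the end.

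**Lemma 4.6.** *Finite languages are admissible. Admissibility is preserved by finite unions and by transducers. Over finite alphabets, it is also preserved by substitution of admissible languages for letters, and by* folding,
$$L\mapsto\{a_1\cdots a_n\,\bar a_n\cdots\bar a_1 : a_1\cdots a_n\in L\},$$
*where $\bar a$ is a new copy of $a$.*

*Proof.* Finite languages and unions follow from Lemma 4.3.

For a transducer and an interpretation $\tau$ of its output, interpret $a$ in dimension $e+h$ by the steps $(t,s)$ such that $(a,b,s)\in\eta$ and $(b,t)\in\tau$ for some $b$. This interpretation is tame. Intersect the resulting relation with $C$ and project.

For a substitution $a\mapsto L_a$, use the pairs in $[L_a]_\tau$ as the steps of $a$.

For folding, work with two copies of the counters. Let $a$ perform a step of $a$ on the first copy and a reversed step of $\bar a$ on the second. The folded word takes $c$ to $c'$ exactly when the original word takes $(c,c')$ to some $(x,x)$. ∎

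Emptiness of an admissible language is decidable, using $e=0$. So is membership, using a finite control.

### 4.3 Path Systems

A *path system* of dimension $e$ has a finite set $Q$ of states and a set $E_{pq}$ of steps for all $p,q\in Q$. Configurations are written $q(c)$. The system is *strongly connected* if the graph of nonempty sets $E_{pq}$ is.

A triple $(p,c,A)$ is *pumpable* if, for every $k$, some $p(c+a)$ with $a\in\mathbb N^A$ reaches some $p(c')$ with $c'\ge k\mathbf 1$. In that case there is, for every $k$, a cycle at $p$ that adds at least $k$ to each counter outside $A$ and is executable from $c$ on those counters.

A *fence* is a family $D=(D_q)_{q\in Q}$ of downward-closed proper subsets of $\mathbb N^e$. It is a *barrier* if no step leads out of it. For tame step sets this is decidable. A set $\Omega$ of counters is *free* at $q(c)$ if $c+\mathbb N^\Omega\subseteq D_q$. Let $b(D)$ exceed all entries of the minimal vectors outside the sets $D_q$.

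**Lemma 4.7.** *The following hold for arbitrary step sets.*

1. *In a strongly connected system, if $(p,c,A)$ is not pumpable, then some barrier satisfies $c+\mathbb N^A\subseteq D_p$.*
2. *For a fence, the set of all counters is never free. If $\Omega$ is a maximal free set at $q(c)$, then $c(i)<b(D)$ for $i\notin\Omega$.*
3. *For a barrier, a free set remains free along every run.*

*Proof.* (1) Let $k$ witness the failure. Let $D$ consist of the configurations that reach no $p(c')$ with $c'\ge k\mathbf 1$. This family is downward closed and closed under steps. Each $D_q$ is proper, since a fixed path from $q$ to $p$ can be executed from large values and then ends at large values.

(2) If all counters were free, downward closure would give $D_q=\mathbb N^e$. If $c(i)\ge b(D)$, increasing counter $i$ does not change which minimal vectors are dominated. So $i$ can be added to any free set.

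(3) Translate the run by the vectors of $\mathbb N^\Omega$. ∎

**Proposition 4.8.** *If all step sets of a path system are tame, then so is the reachability relation between any two states.*

The proof is in Appendix B.

### 4.4 Extended GVAS and Ranks

An *extended GVAS* of dimension $d$ has a finite set of nonterminals and, for each nonterminal $X$, an admissible language $P_X$. The letters of $P_X$ are nonterminals and steps of dimension $d$. Each $w\in P_X$ is a rule $X\to w$, and derivation trees are defined as usual. Let
$$R_X=\{(l,r): l\xrightarrow{w}r\text{ for some word of steps }w\text{ derived from }X\}.$$
This set is recursively enumerable.

A *run tree* is a derivation tree together with an execution of its yield. Each node carries a *fact* $c=(l,r)\in\mathbb N^{2d}$, formed by the counter values before and after its own yield. The two coordinates belonging to counter $x$ are $x^{\mathrm L}$ and $x^{\mathrm R}$.

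**Theorem 4.9.** *In every extended GVAS, all relations $R_X$ are tame.*

*Contexts.* Let $\sigma=(\sigma_X)$ be a family of subsets of $\mathbb N^{2d}$. A word runs *under $\sigma$* if it runs after each occurrence of a nonterminal $Y$ is replaced by a step from $\sigma_Y$.

Define a path system $\mathcal P(\sigma)$ of dimension $2d$ whose states are the nonterminals. It has a step from $X(l,r)$ to $Y(l',r')$ whenever there is a rule $X\to\alpha Y\beta$ with $l\xrightarrow{\alpha}l'$ and $r'\xrightarrow{\beta}r$ under $\sigma$. Thus $\mathcal P(R)$ leads from $X(l,r)$ to $Y(l',r')$ exactly when $X\Rightarrow\alpha Y\beta$ for words of steps with $l\xrightarrow{\alpha}l'$ and $r'\xrightarrow{\beta}r$.

Let $\mathrm{Path}(\sigma)_X$ be the set of facts $c$ such that $X(c)$ reaches some $Y(l',r')$ in $\mathcal P(\sigma)$ and some rule of $Y$ takes $l'$ to $r'$ under $\sigma$. If $\sigma\subseteq R$, then $\mathrm{Path}(\sigma)\subseteq R$.

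**Lemma 4.10.** *If $\sigma$ is tame, so are the step sets of $\mathcal P(\sigma)$ and the family $\mathrm{Path}(\sigma)$.*

*Proof.* Interpret $P_X$ with two copies of the counters and a finite control that selects one occurrence of $Y$. Letters before it act on the first copy, and letters after it on the second. Admissibility makes the step sets tame. Now apply Proposition 4.8 and Lemma 4.3. ∎

*Ranks.* The *vector* of a rule $X\to w$ is $(\Delta(w),\#(w)-e_X)$. Here $\Delta(w)$ sums the displacements of the steps in $w$, and $\#(w)$ counts its nonterminals. Let $\Pi$ be the set of all rule vectors. It is tame, since both sums can be accumulated in counters. The vectors in a complete tree of $X$ with displacement $z$ add up to $(z,-e_X)$. The *rank* of the grammar is $(d,\dim\operatorname{span}\Pi)$, ordered lexicographically.

A *KLM component* is an extended GVAS in which every nonterminal has a complete derivation tree and the dependency graph is strongly connected. It is *branching* if some rule contains two occurrences of nonterminals.

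**Lemma 4.11 (Division).** *If Theorem 4.9 holds for the branching components of rank at most $\kappa$, then it holds for all extended GVAS of rank at most $\kappa$.*

*Proof.* Emptiness tests determine the nonterminals that have a complete tree. Delete the others and every rule that mentions them, and compute the dependency graph. Treat its strongly connected components from the bottom up.

In each of them, use a transducer to replace every lower nonterminal $Y$ by the steps of $R_Y$, which is already known to be tame. This preserves the relations. Each new rule vector is a sum of old ones, so the rank does not grow. If the resulting component is not branching, its relations are $\mathrm{Path}(\emptyset)$, and Lemma 4.10 applies. ∎

## 5 Decomposing KLM Components

We prove Theorem 4.9 by induction on the rank. For $d=0$, it only asks which nonterminals have a complete tree. By Lemma 4.11, we may therefore fix a branching component with $d\ge1$ and assume the theorem for all smaller ranks. The path system $\mathcal P(R)$ is strongly connected.

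### 5.1 Perfectness

Let $M,G,K,Z$ be obtained from $\Pi$ as in Section 4.1, and put $f_X(l,r)=(r-l,-e_X)$. Then $f_X(R_X)\subseteq M$. A vector is *balanced* if its second part is zero.

Fix a nonterminal $X_0$ and a derivation $X_0\Rightarrow\alpha X_0\beta$, with $\alpha,\beta$ words of steps, whose main branch visits every nonterminal. The sum $o$ of its rule vectors is balanced, and its rules connect every nonterminal to every other. Lemma 2.1 therefore gives:

> **(E)** If $H$ is a nonempty multiset of nonterminals and $(z,-H)-o\in M$, then some forest with roots $H$ has total displacement $z$.

For a linear set $S'\subseteq\mathbb N^{2d}$, let $A(S')$ be the set of coordinates that are not constant on $S'$. Every direction of $S'$ is positive on $A(S')$ and zero elsewhere.

**Definition 5.1 (Perfectness).** A linear set $S'\subseteq\mathbb N^{2d}\cap f_X^{-1}(Z)$ is *perfect at $X$* if it is generic for $f_X$, and $(X,c,A(S'))$ is pumpable in $\mathcal P(R)$ for $c\in S'$.

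The two decompositions handle the two ways in which perfectness can fail.

### 5.2 Algebraic Decomposition

**Lemma 5.2.** *Let $\varphi$ be an integer linear form that is nonnegative and not identically zero on $\Pi$, and let $B\in\mathbb N$. Then $\{c\in R_X:\varphi(f_X(c))=B\}$ is tame.*

*Proof.* Give each rule the weight that $\varphi$ assigns to its vector. Introduce nonterminals $Y^j$ for $0\le j\le B$. A rule of $Y^j$ is a rule of $Y$ with superscripts attached to its nonterminals, such that its weight and these superscripts add up to $j$. These rule sets are images under transducers, so they are admissible. The trees of $Y^j$ are the trees of $Y$ of total weight $j$. The set in the statement is therefore $R_{X^B}$.

The nonterminals $Y^0$ form a grammar whose rule vectors lie in $\Pi\cap\ker\varphi$. Its rank is smaller, so its relations are tame.

For $j>0$, a rule of $Y^j$ contains at most one nonterminal with superscript $j$, and none with a larger one. Replace the nonterminals with smaller superscripts by their relations. The remaining grammar has relations $\mathrm{Path}(\emptyset)$. Lemma 4.10 and induction on $j$ finish the proof. ∎

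### 5.3 Combinatorial Decomposition

*Hard-encoding a counter.* Fix a bound $B$, a counter $x$ and a tame family $\sigma\subseteq R$. We build an extended GVAS of dimension $d-1$ with nonterminals $(Y,s,t)$, where $0\le s,t\le B$. The rules of $(Y,s,t)$ come from those of $Y$ through a transducer with one private counter, which starts at $s$ and ends at $t$. The transducer acts as follows.

- A step is output without its $x$-component, which is performed on the private counter.
- A nonterminal $Y'$ may be replaced by a step from $\sigma_{Y'}$, which is treated in the same way.
- Alternatively, $Y'$ is output as some $(Y',s',t')$, and the private counter performs the step $(s',t')$.

Let $\mathrm{Low}_x(\sigma)_Y$ consist of the facts of the nonterminals $(Y,s,t)$, with $s$ and $t$ put back at the coordinates $x^{\mathrm L}$ and $x^{\mathrm R}$. This family is tame by the induction hypothesis. It is contained in $R$, by induction on derivations and translation of runs.

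It contains the root fact of any run tree with the following shape. There is a connected set of nodes, containing the root, whose facts have $x^{\mathrm L},x^{\mathrm R}\le B$. Every other child of these nodes has its fact in $\sigma$.

Now put
$$\rho_0=\emptyset,\qquad \rho_{j+1}=\mathrm{Path}\Big(\rho_j\cup\bigcup_x\mathrm{Low}_x(\rho_j)\Big),\qquad \rho^B=\rho_{2d}.$$
Each $\rho^B$ is a tame subfamily of $R$. We shall show that it captures all run trees inside a barrier, for a suitable $B$.

*Forks.* A barrier may bound only one end of a counter, whereas hard-encoding needs both. The other end is controlled through pairs of nodes.

A *fork over $\sigma$* is a triple $X(c),Y_1(c_1),Y_2(c_2)$, with $c_i=(l_i,r_i)\in\sigma_{Y_i}$, obtained as follows. Take a rule of $X$, select two occurrences of nonterminals in it, and assign facts to them. The three remaining parts of the rule must run under $\sigma$ between the values prescribed by $c$ and these two facts. The first selected occurrence must reach $Y_1(c_1)$ in $\mathcal P(\sigma)$, and the second must reach $Y_2(c_2)$.

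For tame $\sigma$, the set of forks is tame. This follows as in Lemma 4.10, with three copies of the counters. For $\sigma\subseteq R$ and $c=(l,r)$, a fork gives a derivation $X\Rightarrow\alpha Y_1\beta Y_2\gamma$ into words of steps with
$$l\xrightarrow{\alpha}l_1,\qquad r_1\xrightarrow{\beta}l_2,\qquad r_2\xrightarrow{\gamma}r.$$

Let $D$ be a fence of dimension $2d$. A fork *exceeds $B$* if some $\Omega$ is a maximal free set at all three of its members, and some counter $x$ satisfies
$$\big(x^{\mathrm R}\notin\Omega\text{ and }l_2(x)>B\big)\quad\text{or}\quad\big(x^{\mathrm L}\notin\Omega\text{ and }r_1(x)>B\big).$$
The bound $B$ is *safe for $D$* if $B\ge b(D)$ and no fork over $\rho^B$ exceeds $B$. Exceeding $B$ is a semilinear condition, so safety is decidable.

**Lemma 5.3.** *If $D$ is a barrier of $\mathcal P(R)$, then every sufficiently large $B$ is safe for $D$.*

*Proof.* Otherwise, forks over $R$ exceed arbitrarily large bounds. By symmetry, take a sequence of them with the same nonterminals, the same $\Omega$ and the same $x$, such that $x^{\mathrm R}\notin\Omega$ and $l_2(x)\to\infty$. Use Lemma 4.7(2) and Dickson's lemma to pass to a subsequence in which the facts $c_2^1,c_2^2,\dots$ are nondecreasing and agree outside $\Omega$. Write
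$$c_2^j-c_2^1=(p_j,p_j')\in\mathbb N^\Omega.$$
Then $p_j(x)\to\infty$.

Take the first fork, with its words $\alpha,\beta,\gamma$ and its values $c,c_1,c_2$. Expand $Y_2$ by a derivation of the fact $c_2^j$. The part to the right of $Y_1$ now runs as
$$r_1+p_j\ \xrightarrow{\beta}\ l_2+p_j\ \longrightarrow\ r_2+p_j'\ \xrightarrow{\gamma}\ r+p_j'.$$
Hence $X(c+(0,p_j'))$ reaches $Y_1(c_1+(0,p_j))$ in $\mathcal P(R)$.

The set $\Omega$ is free at the former configuration, because $(0,p_j')\in\mathbb N^\Omega$. By Lemma 4.7(3), it is free at the latter. Since $D$ is downward closed and $p_j(x)\to\infty$, the set $\Omega\cup\{x^{\mathrm R}\}$ is free at $Y_1(c_1)$. This contradicts maximality. ∎

**Lemma 5.4 (Capturing).** *Let $B$ be safe for $D$, and let $D$ be a barrier of $\mathcal P(\sigma)$. Let $T$ be a run tree whose root fact lies in $D$ and whose other facts lie in $\sigma$. Then every fact of $T$ lies in $\rho^B$.*

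*Proof.* We use induction on $T$. Every edge of $T$ is a step of $\mathcal P(\sigma)$, so all facts of $T$ lie in $D$. By induction, those below the root lie in $\rho^B$.

By Lemma 4.7(3), we can label the nodes from the top down with maximal free sets that only grow along edges. A *region* is a maximal connected set of nodes with the same label $\Omega$. We prove, by induction on $j$, that the root of a region with $|\Omega|\ge2d-j$ has its fact in $\rho_j$. For $j=0$ there is no such region, by Lemma 4.7(2). The case $j=2d$ gives the lemma.

Consider such a region with $j\ge1$. Some coordinate lies outside $\Omega$, say $x^{\mathrm R}$, the case of $x^{\mathrm L}$ being symmetric. Children that leave the region are roots of regions with larger labels, so their facts lie in $\rho_{j-1}$.

Call a node of the region *inner* if another node of the region lies entirely to its left. These two nodes and their lowest common ancestor form a fork over $\rho^B$, and all three are labelled $\Omega$. By safety, an inner node has $x^{\mathrm L}\le B$. It has $x^{\mathrm R}\le B$ by Lemma 4.7(2). Its descendants within the region are inner too. Its fact therefore lies in $\mathrm{Low}_x(\rho_{j-1})$.

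The nodes of the region that are not inner are pairwise comparable and form a path from its root. Every child off this path has its fact in $\rho_{j-1}\cup\mathrm{Low}_x(\rho_{j-1})$. So the root of the region has its fact in $\rho_j$. ∎

**Corollary 5.5.** *Given a fence $D$ that is a barrier of $\mathcal P(R)$, the family $R\cap D$ is tame.*

*Proof.* Search for a safe $B$, which exists by Lemma 5.3. Lemma 5.4 with $\sigma=R$ gives $R\cap D=\rho^B\cap D$. ∎

### 5.4 Finding Pumps

We cannot yet recognize the barriers of $\mathcal P(R)$, since its steps depend on $R$. We first recognize those that exist for a linear reason.

For an envelope $Z'$, let $R^{Z'}_Y=\mathbb N^{2d}\cap f_Y^{-1}(Z')$. This semilinear set contains $R_Y$, so every barrier of $\mathcal P(R^{Z'})$ is a barrier of $\mathcal P(R)$.

Call a set $A$ of coordinates *open* if $\mathcal P(R)$ has a cycle at $X_0$ that strictly increases every coordinate outside $A$.

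**Lemma 5.6.** *Openness is decidable. If $A$ is not open, then for all $X$ and $c$ there are an envelope $Z'$ and a barrier $D$ of $\mathcal P(R^{Z'})$ with $c+\mathbb N^A\subseteq D_X$.*

*Proof.* We first claim that if $\mathcal P(R^Z)$ has a cycle at $X_0$ increasing all coordinates outside $A$, then $A$ is open.

The component is branching and strongly connected. So every rule occurs in some derivation $X_0\Rightarrow\alpha X_0\beta$ with $\alpha,\beta$ words of steps. Add up such derivations for finitely many rules whose vectors span the same space as $\Pi$. This gives a balanced vector $w_0=(\delta,0)$ in the relative interior of $K$.

The given cycle is a derivation $X_0\Rightarrow\alpha X_0\beta$ in which $\alpha$ and $\beta$ may contain nonterminals. Each occurrence of a nonterminal $Y$ in them is assigned a displacement $z$ with $(z,-e_Y)\in K$. Let $y_\alpha$ and $y_\beta$ be the sums of these vectors in $\alpha$ and in $\beta$. Take $N>\|\delta\|_\infty$. By Lemma 4.4(2), some $m\ge1$ satisfies
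$$m(Ny_\alpha+w_0)-o\in M\qquad\text{and}\qquad m(Ny_\beta+w_0)-o\in M.$$

Repeat the cycle $mN$ times. By (E), the nonterminals on either side, if there are any, can be expanded into complete trees. Their total displacement on that side differs from the assigned one by $m\delta$. Each coordinate outside $A$ then grows by at least $mN-m\|\delta\|_\infty>0$. This proves the claim.

To decide openness, run two searches. One looks for a cycle of $\mathcal P(R)$ as required. The other looks for an envelope $Z'$ such that $\mathcal P(R^{Z'})$ has no such cycle, which Proposition 4.8 can test. By the claim, exactly one search succeeds.

If the second succeeds, no $(X,c,A)$ is pumpable in $\mathcal P(R^{Z'})$. Otherwise, a large pump at $X$, joined to $X_0$ by fixed paths, would be such a cycle. Lemma 4.7(1) now gives the barrier. ∎

Find a witnessing cycle for each open set, and let $\theta$ be so large that all these cycles are executable from $\theta\mathbf 1$. Define
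$$U_X=\{c: X(c)\text{ reaches some }X_0(c')\text{ with }c'\ge\theta\mathbf 1\text{ in }\mathcal P(R)\}.$$
The sets $U_X$ are nonempty, upward closed and recursively enumerable. Their complements form a barrier of $\mathcal P(R)$.

If $c\in U_X$ and $A$ is open, then $(X,c,A)$ is pumpable. To see this, add a large vector of $\mathbb N^A$, go to $X_0$, repeat the cycle for $A$, and return to $X$ along a fixed path.

## 6 Perfect KLM Components

**Lemma 6.1 (Iteration).** *A linear set that is perfect at $X$ is asymptotic to $R_X$.*

*Proof.* Let $S'$ be the set and $A=A(S')$. Take $(l,r)\in S'$ and a direction $(a,a')$. Then $w=(a'-a,0)$ lies in the relative interior of $K$, and $z=f_X(l,r)$ lies in $G$.

Since the component is branching, there is a derivation $X\Rightarrow\alpha X\beta X\gamma$ with $\alpha,\beta,\gamma$ words of steps. Let $g=(\Delta(\alpha\beta\gamma),e_X)$ be its vector, and put $k=\|\gamma\|+1$.

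Pumpability gives a derivation $X\Rightarrow\alpha'X\beta'$ with vector $p=(\Delta(\alpha'\beta'),0)$. On the coordinates outside $A$, the word $\alpha'$ is executable from $l$, the word $\beta'$ is executable backwards from $r$, and $(\Delta(\alpha'),-\Delta(\beta'))$ is at least $k$.

By Lemma 4.4(2), we can choose $m\ge k+\|\alpha'\beta'\|$ with
$$z+mw-o\in M\qquad\text{and}\qquad mw-p-g-o\in M.$$
Both vectors have second part $-e_X$. By (E), $X$ derives words of steps $t$ and $t'$ whose trees have vectors $z+mw$ and $mw-p-g$. Hence $X$ derives
$$W_n=(\alpha')^n\,(\alpha t'\beta)^n\,t\,\gamma^n\,(\beta')^n,$$
and $\Delta(W_n)=r-l+(n+1)m(a'-a)$. We show that, for all large $n$, the word $W_n$ takes $l+(n+1)ma$ to $r+(n+1)ma'$.

The prefix $(\alpha')^n$ is executable and ends above $nk\mathbf 1$. Outside $A$, this holds by the choice of the pump. On $A$, it holds by the choice of $m$. Symmetrically, the suffix $(\beta')^n$ is executable and starts above $nk\mathbf 1$.

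Each copy of $\gamma$ changes a counter by at most $k-1$. So all counters are at least $n$ before and after each copy. They are therefore at least $n-\|t\|$ just before $t$.

The values between the copies of $\alpha t'\beta$ lie on the segment joining two vectors above $(n-\|t\|)\mathbf 1$. The words $\alpha t'\beta$, $t$ and $\gamma$ do not depend on $n$, so all their copies are executable once $n$ is large. A sufficiently large multiple of $m$ now satisfies Definition 4.1. ∎

**Lemma 6.2.** *Let $V\subseteq U$ be an upward-closed family, given by its minimal vectors. Then $R\cap V$ is tame.*

*Proof.* We apply Lemma 4.2 to $R_X\cap V_X$. The following sets have certificates, and these can be enumerated:

1. the complement of $V_X$, and the complement of $f_X^{-1}(Z')$ for each envelope $Z'$, on which the relation is empty;
2. the sets $\{c:\varphi(f_X(c))=B\}$ of Lemma 5.2;
3. the sets $D_X$, where $D$ is a barrier of some $\mathcal P(R^{Z'})$, by Corollary 5.5.

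Let $S$ be linear. Its part outside $V_X\cap f_X^{-1}(Z)$ is certified by (1). Split the rest by Lemma 4.4(3). The bounded pieces are certified by (2).

Let $S'$ be a generic piece. If $A(S')$ is not open, then $S'$ is certified by (3), by Lemma 5.6. If $A(S')$ is open, then $S'$ is perfect, because $S'\subseteq U_X$. By Lemma 6.1, it is asymptotic to $R_X$. Since $S'\subseteq V_X$, it is also asymptotic to $R_X\cap V_X$. ∎

It remains to join the two halves. The set $U$ cannot be computed directly, so we search for a fence that can be verified against relations already known to be tame.

> **Algorithm 1: The relations of a branching component**
>
> **Step 1.** Determine the open sets and compute $\theta$.
>
> **Step 2.** Examine all pairs $(D,B)$ of a fence and a bound in dovetailed fashion, until one pair passes the following checks, in this order:
>
> (a) every minimal vector outside $D$ is found in the enumeration of $U$;
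>
> (b) $B$ is safe for $D$;
>
> (c) $D$ is a barrier of $\mathcal P(\sigma)$, where $\sigma=\rho^B\cup(R\setminus D)$.
>
> **Step 3.** Return $\sigma$.

*Proof of Theorem 4.9.* Once (a) succeeds, Lemma 6.2 shows that $\sigma$ is tame, so (c) is decidable.

The search ends. Let $D$ be the complement of $U$. It passes (a). It is a barrier of $\mathcal P(R)$, so it passes (b) for large $B$ by Lemma 5.3. It passes (c) because $\sigma\subseteq R$.

Suppose that $(D,B)$ passes all three checks. We show that $R\subseteq\sigma$ by induction on run trees. A root fact outside $D$ lies in $R\setminus D$. If the root fact lies in $D$, then all facts below it lie in $\sigma$ by induction, and Lemma 5.4 puts it in $\rho^B$. Hence $R=\sigma$ is tame. This completes the induction on the rank. ∎

**Corollary 6.3.** *Suppose that a grammar over a finite alphabet has, for each nonterminal, an admissible language of right sides. Then the language it generates is admissible.*

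*Proof.* Given a tame interpretation, replace each terminal by its steps, using a transducer. Apply Theorem 4.9 to the resulting extended GVAS. ∎

**Theorem 1.1 (restated).** *Reachability is decidable for vector addition systems controlled by tree-adjoining grammars, by any level of Weir's hierarchy, or by ordered multi-stack automata.*

*Proof.* By (T2), it suffices to show that these languages are admissible. Context-free languages are admissible by Corollary 6.3, since their rule sets are finite.

*Weir's hierarchy.* Let $C\in\mathcal W_k$ be admissible, and consider a grammar controlled by $C$. The words of $C$ that are complete spines starting at $X$ form an admissible language $C_X$, since being such a spine is a regular condition.

Write the right side of a rule $\pi$ as $\alpha_\pi s_\pi\beta_\pi$, with $s_\pi$ distinguished. Fold $C_X$. Replace $\bar\pi$ by $\beta_\pi$. Replace $\pi$ by $\alpha_\pi$ if $s_\pi$ is a nonterminal, and by $\alpha_\pi s_\pi$ otherwise.

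By Lemma 4.6, the resulting language $P_X$ is admissible. It consists of the sentential forms produced by one allowed spine from $X$, and each nonterminal in such a form starts a new spine. So the grammar with right sides $P_X$ generates the controlled language. By Corollary 6.3, every language in $\mathcal W_{k+1}$ is admissible.

*Ordered automata.* We use induction on the number $n$ of stacks, in the spirit of the grammars of [6]. For $n=0$, the language is regular.

For $n\ge1$, delete the pops of stack $n$, and turn each push of $\xi$ on that stack into the reading of a new letter $\xi$. Let $K_{pq}$ be the language of this ordered $(n-1)$-stack automaton from $p$ to $q$, with empty stacks at both ends. It is admissible by induction.

Let $[p,\xi,q]$ stand for the runs from $p$ to $q$ that begin by popping $\xi$ from stack $n$. Such a run must have stacks $1,\dots,n-1$ empty at both ends. It must not touch what lay below $\xi$, and it must end with exactly that content on stack $n$. The rules are
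$$[p,\xi,q]\to u\,[q_m,\xi_m,q_{m-1}]\cdots[q_1,\xi_1,q_0],\qquad q_0=q.$$
Here some transition pops $\xi$ from $p$ to $p'$, and some word of $K_{p'q_m}$ projects to $u$ on the input letters and to $\xi_1\cdots\xi_m$ on the stack letters. The start symbol has the same rules without the initial pop, from the initial state to a final state.

These rules generate the language of the automaton, because the lower stacks are empty at every pop of stack $n$. Each rule set is a finite union of languages obtained from some $K_{p'q_m}$ by folding, erasing letters, and attaching states with a finite control. Lemma 4.6 and Corollary 6.3 finish the proof. ∎

## 7 Conclusion

Reachability remains decidable when context-free control is replaced by tree-adjoining grammars, by any level of Weir's hierarchy, or by ordered multi-stack automata. It becomes undecidable at the next step of both MCFG hierarchies, and for scope-bounded automata. Bounded treewidth alone is therefore not enough for a class of systems to be combined with counters.

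*Future research.* Our searches terminate by Dickson's lemma and by properties of covers that we never compute. We obtain no complexity upper bound, and finding one is the main remaining question. It would also be interesting to characterize the multiple context-free languages that are admissible. Weir's hierarchy shows that this class is not determined by fan-out.

## A Proofs in Section 3

We prove Theorem 1.2. Consider machines with one register, initially 1, and instructions $I=(q,a,b,a',b',q')$. Such an instruction goes from state $q$ with value $at+b$ to state $q'$ with value $a't+b'$, for any $t\in\mathbb N$. Halting is undecidable, by encoding two counters as $2^i3^j$ [22]. Add a last instruction that sends every value to 0 and leads from the halting state to a new state $q_f$.

A *trace* is a path of instructions from the initial state $q_0$ to $q_f$, with a value of $t$ chosen for each instruction. Let $n_i$ and $m_i$ be the values before and after its $i$-th instruction, for $1\le i\le k$. Put $m_0=1$, and note that $m_k=0$. The machine halts exactly when some trace is *consistent*, meaning that $n_{i+1}=m_i$ for all $0\le i<k$.

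### A.1 Multiple Context-Free Grammars

Write $\oplus$ and $\ominus$ for the updates $+1$ and $-1$. Encode a trace by the word
$$\oplus\;A_1B_0\;A_2B_1\cdots A_kB_{k-1},\qquad A_i=\ominus^{n_i}\oplus^{2n_i+m_i},\qquad B_i=\ominus^{2m_i}.$$

Put $\epsilon_i=\sum_{j<i}(m_j-n_{j+1})$. Starting from 0, the counter equals $m_i-\epsilon_i$ just before $A_{i+1}$, and it equals $-\epsilon_k$ at the end.

Suppose that the word is executable. The first part of $A_{i+1}$ forces $m_i-n_{i+1}\ge\epsilon_i$. Since $\epsilon_0=0$, induction shows that all differences $m_i-n_{i+1}$ are nonnegative. Their sum $\epsilon_k$ is at most 0, so the trace is consistent. Conversely, the word of a consistent trace takes 0 to 0. Thus reachability and coverability of 0 from 0 are both equivalent to halting.

These words are generated with fan-out 2 by the following rules, where $I$ ranges over the instructions:
$$
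\begin{aligned}
&X_{q_0}(\oplus,\ \ominus^2)\leftarrow\\
&Z_I(\ominus^{b}\oplus^{2b+b'},\ \ominus^{2b'})\leftarrow\\
&Z_I(\ominus^{a}z_1\oplus^{2a+a'},\ z_2\ominus^{2a'})\leftarrow Z_I(z_1,z_2)\\
&X_{q'}(x_1z_1x_2,\ z_2)\leftarrow X_q(x_1,x_2),\ Z_I(z_1,z_2)\\
&S(x_1x_2)\leftarrow X_{q_f}(x_1,x_2).
\end{aligned}
$$
For a non-branching grammar of fan-out 3, replace the three middle rules by
$$
\begin{aligned}
&Y_I(x_1\ominus^{b},\ \oplus^{2b+b'}x_2,\ \ominus^{2b'})\leftarrow X_q(x_1,x_2)\\
&Y_I(y_1\ominus^{a},\ \oplus^{2a+a'}y_2,\ y_3\ominus^{2a'})\leftarrow Y_I(y_1,y_2,y_3)\\
&X_{q'}(y_1y_2,\ y_3)\leftarrow Y_I(y_1,y_2,y_3).
\end{aligned}
$$
This grammar is well-nested.

### A.2 Scope-Bounded Automata

Use counters $x_0,x_1,y$ and stacks $0,1$, with indices of both taken modulo 2. Initially $x_1=1$ and the other counters are 0.

Phase $F_i$ guesses the $i$-th instruction and its parameter $t$, and records both on stack $i$, with $t$ in unary. While pushing, it subtracts $n_i$ from $x_i$, adds $m_i$ to $x_{i+1}$, and adds $n_i$ to $y$. Phase $G_i$ pops this record and subtracts $m_i$ from $y$. Phase $G_0$ just subtracts 1 from $y$. The automaton runs
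$$F_1G_0\,F_2G_1\cdots F_kG_{k-1}\,G_k.$$
At most two changes of the active stack separate a push from its pop.

Suppose that $n_j=m_{j-1}$ for all $j<i$. Then, before $F_i$, we have $x_i=m_{i-1}$ and the other counters are 0. So $F_i$ forces $n_i\le m_{i-1}$, and $G_{i-1}$ forces $n_i\ge m_{i-1}$. Hence the executable traces are exactly the consistent ones, and these end with all counters at 0. This completes the proof of Theorem 1.2. ∎

## B Proofs in Section 4

### B.1 Tame Sets

*Proof of Lemma 4.2.* By induction on the dimension, every semilinear $S$ is a finite union of certified sets and of linear sets asymptotic to $X$.

For (T1), cover each certified piece using (T1) for its tame set $Y$. The rays can be kept inside the piece, where $Y$ and $X$ agree.

For (T2), run two searches. One looks for a point of $X\cap S$. The other looks for finitely many certificates whose semilinear sets cover $S$, and then answers by querying their tame sets. If $X\cap S$ is nonempty, the first search ends. Otherwise no piece is asymptotic, so the second ends. ∎

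*Proof of Lemma 4.3.* Semilinear sets and unions are immediate. So is intersection with a semilinear set, since rays can be kept inside their linear sets.

For an affine image $f(X)$, cover $X\cap f^{-1}(S)$ by asymptotic sets $L_i$. Every direction of $f(L_i)$ has a multiple that is the image of a direction of $L_i$ under the linear part of $f$. So $f(L_i)$ is asymptotic to $f(X)$. Emptiness of $f(X)\cap S$ is that of $X\cap f^{-1}(S)$.

For a product $X_1\times X_2$, we apply Lemma 4.2. Tame sets are decidable, so the product is recursively enumerable. Let $\pi_1,\pi_2$ be the projections. Use the certificates $(S',\emptyset)$ for which $\pi_i(S')\cap X_i=\emptyset$ for some $i$.

Given a linear $S$, cover each $X_i\cap\pi_i(S)$ by asymptotic subsets of $\pi_i(S)$. The points of $S$ with a component outside these covers form two certified sets. The other points form finitely many linear sets $S'$, each contained in a product $L_1\times L_2$ of members of the covers.

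Suppose $\dim S'=\dim S$. Then the sets $\pi_i(S')\subseteq L_i\subseteq\pi_i(S)$ all have the same dimension. Hence directions of $S'$ project to directions of $L_i$. Taking a common multiple of the two values of $m$ shows that $S'$ is asymptotic to the product.

Finally, an intersection is a projection of a product restricted to the diagonal. ∎

*Proof of Lemma 4.4.* (1) We show by induction on $\dim S$ that, for linear $S$, the set $\Pi\cap S$ lies in the cone generated by finitely many integer vectors of $K$.

Cover $\Pi\cap S$ by asymptotic subsets of $S$, and split these into linear sets with independent periods. Pieces of smaller dimension are handled by induction. Any other piece $L=b+\mathbb N(P)$ is asymptotic to $\Pi$. Its directions lie in the closed cone $K$, so $P\subseteq K$. It contains a point $x\in\Pi$, and $x+\mathbb N(P)$ lies in the cone generated by $x$ and $P$. The rest of $L$ is a finite union of linear sets of smaller dimension, which are handled by induction.

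(2) Write $z=y_1-y_2$ with $y_1,y_2\in M$. For a small rational $\epsilon>0$, the point $w-\epsilon y_2$ lies in the relative interior of $K$. It therefore lies in the convex cone generated by $\Pi$. Being rational, it has a positive multiple in $M$. So $mw-ky_2\in M$ for some integers $m,k\ge1$. Then $mw\in M$, and
$$z+mw=y_1+(k-1)y_2+(mw-ky_2)\in M.$$

(3) Split $S\cap f^{-1}(Z)$ into linear sets. The linear part of $f$ maps the periods of each of them into $K$.

If all these images lie in one proper face of $K$, choose an integer form $\varphi$ that is nonnegative on $K$ and vanishes on that face but not on $K$. The piece is then bounded. Otherwise, no strictly positive combination of the images lies in a proper face, and the piece is generic. ∎

### B.2 Path Systems

*Proof of Proposition 4.8.* A step $(u,v)$ from $p$ to $q$ has the vector $(v-u,e_q-e_p)$. Let $\Pi$ be the tame set of these vectors. We use induction on $(e,\dim\operatorname{span}\Pi)$. The case $e=0$ is graph reachability.

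A run passes through the strongly connected components in order. By Lemma 4.3, we may therefore assume that the system is strongly connected. Fix states $p,q$, let $X$ be the reachability relation between them, and put $f(c,c')=(c'-c,e_q-e_p)$. We apply Lemma 4.2 with three kinds of certificates.

*Empty sets.* The relation $X$ has no point outside $\mathbb N^{2e}\cap f^{-1}(Z')$, for any envelope $Z'$.

*Algebraic decomposition.* Let $\varphi$ be an integer form that is nonnegative and not identically zero on $\Pi$. The steps on which $\varphi$ vanishes form a system with a smaller span, whose relations are tame. A run with $\varphi(f(c,c'))=B$ uses at most $B$ other steps. So on $\{\varphi\circ f=B\}$, the relation $X$ agrees with a finite union of compositions of tame relations.

*Combinatorial decomposition.* Let $D$ be a barrier. Along a run that starts in $D$, choose an increasing chain of maximal free sets. By Lemma 4.7, the run splits into at most $e$ segments, joined by single steps, such that on each segment some counter stays below $b(D)$.

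Storing that counter in the state gives a path system of dimension $e-1$ with tame steps. So the relation of such segments is tame, and $D_p\times\mathbb N^e$ is certified. The barriers of the reversed system certify sets $\mathbb N^e\times D_q$ in the same way.

By Lemma 4.4(3), it remains to consider a generic linear set $S'\subseteq\mathbb N^{2e}\cap f^{-1}(Z)$. Take $(c,c')\in S'$. Let $A$ and $A'$ be the source and target counters that are not constant on $S'$. If $(p,c,A)$ is not pumpable, or $(q,c',A')$ is not pumpable in the reversed system, then $S'$ is certified by Lemma 4.7(1). Assume that both are pumpable. We show that $S'$ is asymptotic to $X$.

Let $F$ be a cycle at $p$ that increases the counters outside $A$ and is executable from $c$ on them. Let $F'$ be a cycle at $q$ with the symmetric property for $c'$ and $A'$. Write $y$ for the sum of the vectors of $F$ and $F'$, and $o$ for the vector of a cycle through all states.

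For a direction $(a,a')$, put $w=(a'-a,0)$. By Lemma 4.4(2), we can choose $m>\|FF'\|$ with
$$f(c,c')+mw-o\in M\qquad\text{and}\qquad mw-y-o\in M.$$
By Euler's theorem, there are a path $W$ from $p$ to $q$ with vector $f(c,c')+mw$, and a cycle $C$ at $q$ with vector $mw-y$.

Consider the path $F^n\,W\,C^n\,(F')^n$ from $c+(n+1)ma$. Its displacement leads to $c'+(n+1)ma'$. The prefix $F^n$ is executable and ends above $n\mathbf 1$. The suffix $(F')^n$ is executable and starts above $n\mathbf 1$. The values between the copies of $C$ lie on the segment joining two vectors above $(n-\|W\|)\mathbf 1$. So the whole path is executable for all large $n$, and $S'$ is asymptotic to $X$. ∎
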